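\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thmn}{Theorem}
\theoremstyle{remark}
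\newtheorem{rmrk}[thm]{Remark}

\title{Infinitesimally Rigid Poisson Manifolds Need Not Be Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The second Poisson cohomology $H^2_\Pi(M)$ is the formal tangent space at $\Pi$ to the moduli space of Poisson structures on $M$. In 2005, Crainic and Fernandes asked whether its vanishing forces every nearby Poisson structure to be diffeomorphic to $\Pi$.

We show that it does not, even for real-analytic structures of constant rank on closed manifolds. We construct such a structure with $H^2_\Pi(M)=0$ which is a $C^\infty$-limit of Poisson structures whose symplectic foliations are not homeomorphic to its own.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Poisson Cohomology}
Lichnerowicz observed in 1977 \cite{Lich} that a Poisson bivector $\Pi$ on a manifold $M$ defines a differential $[\Pi,\cdot\,]$ on multivector fields. Its cohomology $H^\bullet_\Pi(M)$ is the \emph{Poisson cohomology}. In degree zero it consists of the \emph{Casimir functions}, the functions constant along the symplectic leaves. In degree two, the cocycles solve the linearisation of the equation $[\Pi,\Pi]=0$, and the coboundaries are the variations of $\Pi$ produced by flows.

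Let $M$ be closed. We call $\Pi$ \emph{infinitesimally rigid} if $H^2_\Pi(M)=0$, and \emph{rigid} if every Poisson structure in some $C^\infty$-neighbourhood of $\Pi$ is the pullback of $\Pi$ by a diffeomorphism. This is a weak form of rigidity, since the diffeomorphism need not be close to the identity.

\section{Rigidity Theorems}
For finite-dimensional deformation problems, infinitesimal rigidity implies rigidity. Weil \cite{Weil} proved this for representations of finitely generated groups, and Nijenhuis and Richardson \cite{NR} for Lie algebras. The known infinite-dimensional results have an analytic hypothesis as well. Hamilton \cite{Ham} showed that a foliation of a closed manifold is rigid if its deformation complex has tame homotopy operators, and El Kacimi Alaoui and Nicolau \cite{EN} applied this to suspensions of linear foliations of tori, extending work of Ghys and Sergiescu \cite{GS}. There is a similar criterion for group actions \cite[Theorem 5.9]{Fisher}. Further infinitesimally rigid foliations were found by Geudens and Zeiser \cite{GZ}.

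In Poisson geometry the basic result is Conn's linearisation theorem \cite{Conn}. M\u{a}rcu\c{t} \cite{Mar} extended it to a rigidity theorem around compact Poisson submanifolds. His hypothesis is that $T^*M$ integrates to a Hausdorff Lie groupoid whose source fibres are compact and have trivial second cohomology. He also showed that no closed connected Poisson manifold of dimension greater than one satisfies this hypothesis.

\section{The Question of Crainic and Fernandes}
In \cite[Section 4]{CF}, Crainic and Fernandes asked whether $H^2_\Pi(M)=0$ alone implies rigidity. To our knowledge, the question has remained open for closed manifolds.

The hypothesis is very restrictive. For a regular Poisson structure it constrains the deformations of the symplectic foliation, those of the leafwise symplectic form, and those which raise the rank. In particular the class of $\Pi$ must vanish, which never happens on a closed symplectic manifold of positive dimension. It is therefore not enough to find a badly behaved foliation or group action and suspend it over a closed symplectic manifold. Any sphere in the base which is non-zero in real homology, for instance, contributes to the second leafwise cohomology.

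\section{The Construction, Results}
Our example depends on a rotation number $\alpha$. We arrange that $\alpha$ can be replaced by rational numbers $\alpha_j\to\alpha$, although it cannot be varied to first order.

In Chapter 3 we write down a system of linear difference equations on a two-torus, depending on $\alpha$. Small divisors ensure that its solution is smooth, while the derivative of the solution in $\alpha$ is not. In Chapter 4 we realise this system in the twisted cohomology of a closed three-manifold $Y$. The construction is made so that cohomology with coefficients in \emph{functions} on the torus does not see the system at all.

It remains to produce symplectic leaves without creating new cohomology. By a theorem of Hilden, Lozano, Montesinos and Whitten, $Y$ underlies a hyperbolic orbifold with integral holonomy. The cone over hyperbolic space is an open subset of $\R^{3,1}$, and its cotangent bundle is exact symplectic. In Chapter 5 we use the units of a number field to wind the cotangent fibres into a compact homogeneous space of a solvable group. In Chapter 6 we assemble the pieces. The cohomology reduces to invariant cochains on this homogeneous space, and then to the cohomology of $Y$. The outcome is the following.

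\begin{thmn}(\textbf{Infinitesimal Rigidity Does Not Imply Rigidity})
There is a closed connected real-analytic manifold $M$ with a real-analytic Poisson structure $\Pi$ of constant rank such that:
\begin{enumerate}
\item $H^2_\Pi(M)=0$;
\item $\Pi$ is the $C^\infty$-limit of Poisson structures $\Pi_j$ on $M$, none of which has symplectic foliation homeomorphic to that of $\Pi$.
\end{enumerate}
\end{thmn}

The example has dimension $43$ and rank $8$. We make no claim that these numbers are optimal.

\chapter{Preliminaries}

\section{Regular Poisson Structures}
A Poisson structure of constant rank is a foliation $\F$ together with a leafwise symplectic form. Let $\nu=TM/T\F$. We write $H^a(\F,\wedge^b\nu)$ for leafwise cohomology with coefficients in $\wedge^b\nu$, taken with the Bott connection. The following fact is standard; see \cite[Chapter 5]{Vais}.

\begin{lem}\label{filt}
If $H^2(\F)$, $H^1(\F,\nu)$ and $H^0(\F,\wedge^2\nu)$ vanish, then $H^2_\Pi(M)=0$.
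\end{lem}
\begin{proof}
For each $b$, the multivector fields with at most $b$ factors not tangent to $\F$ form a subcomplex. The quotient of two consecutive subcomplexes is $\Gamma(\wedge^\bullet T\F\otimes\wedge^b\nu)$. The leafwise symplectic form identifies it with the Bott complex $\Omega^\bullet(\F,\wedge^b\nu)$, shifted by $b$.
\end{proof}

\section{Handles, Local Coefficients}
Let $*$ denote the anti-involution $g\mapsto g^{-1}$ of a group ring. For a matrix $J$ over a group ring, $J^*$ denotes the conjugate transpose.

Suppose that $G_0$ is the fundamental group of a closed connected oriented three-manifold $Y_0$. Adjoin equal numbers of generators and relations:
\[
G=\langle G_0,e_0,\dots,e_n\mid r_0,\dots,r_n\rangle .
\]
Let $J=(\partial r_i/\partial e_j)$ be the matrix of Fox derivatives. For a $G$-module $\cW$, the kernel of $J$ on $\cW^{n+1}$ consists of the values on $e_0,\dots,e_n$ of those cocycles $G\to\cW$ which vanish on $G_0$. Hence there is an exact sequence
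\begin{equation}\label{fox}
H^0(G_0,\cW)\longrightarrow\ker J\longrightarrow H^1(G,\cW)\longrightarrow H^1(G_0,\cW).
\end{equation}
The next lemma is a standard handle construction.

\begin{lem}\label{handles}
There is a closed connected oriented three-manifold $Y$ with a surjection $\pi_1(Y)\to G$ such that, for every $G$-module $\cW$:
\begin{enumerate}
\item if $J^*$ is injective on $\cW^{n+1}$, then $H^1(Y,\cW)\cong H^1(G,\cW)$;
\item if $J$ and $J^*$ are bijective on $\cW^{n+1}$, then $H^\bullet(Y,\cW)\cong H^\bullet(Y_0,\cW)$.
\end{enumerate}
\end{lem}
\begin{proof}
To the top of $Y_0\times[0,1]$ attach an oriented $1$-handle for each $e_j$. Then attach $2$-handles along disjoint framed circles representing the $r_i$. This gives an oriented cobordism $W$ from $Y_0$ to a manifold $Y$, with $\pi_1(W)=G$. Seen from $Y$, the handles have indices $2$ and $3$. So $Y$ is connected and $\pi_1(Y)\to G$ is onto.

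The cochain complex of $(W,Y_0)$ is $J:\cW^{n+1}\to\cW^{n+1}$, in degrees $1$ and $2$. By Poincar\'e--Lefschetz duality, that of $(W,Y)$ is $J^*:\cW^{n+1}\to\cW^{n+1}$, in degrees $2$ and $3$. Both claims follow from the exact sequences of these pairs.
\end{proof}

\section{The Universal Orbifold, Linear Forms in Logarithms}
\begin{thm}\label{univ}(\cite{HLMW}; \cite[Theorems 1 and 4]{HLM})
The hyperbolic tetrahedral Coxeter group $[5,3,4]$ has a subgroup $U$ of finite index with the following properties.
\begin{enumerate}
\item Every closed connected oriented three-manifold is homeomorphic to $\Hy^3/\Gamma$ for some subgroup $\Gamma\subset U$ of finite index.
\item There is a homomorphism $\varpi:U\to\Z/4$ whose kernel acts freely on $\Hy^3$.
\end{enumerate}
\end{thm}

Here $U$ is the orbifold group of the Borromean rings with isotropy of order $4$, and $\varpi$ sends each meridian to $1$.

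Put $\kk=\Q(\sqrt2,\sqrt5)\subset\R$, with ring of integers $\cO_\kk$. The entries $-2\cos(\pi/m_{ij})$ of the Gram matrix of $[5,3,4]$ lie in $\cO_\kk$. The geometric representation therefore embeds $U$ in $\mathrm{GL}_4(\cO_\kk)$. It preserves a symmetric $\cO_\kk$-valued form $\langle\,,\rangle$ of signature $(3,1)$, and $\Hy^3$ is one sheet of $\{\langle x,x\rangle=-1\}\subset\R^{3,1}$.

\begin{thm}\label{baker}(Baker, Feldman; \cite[Theorem 3.1]{Baker})
Fix logarithms of two non-zero algebraic numbers $\beta_1,\beta_2$. There are $\gamma,d>0$ such that, for every non-zero $k\in\Z^2$, the number $k_1\log\beta_1+k_2\log\beta_2$ either vanishes or has modulus at least $\gamma|k|^{-d}$.
\end{thm}

\begin{dfn}
Let $\|\cdot\|$ be the distance to the nearest integer. A real number $\alpha$ is \emph{Diophantine} if there are $\gamma,d>0$ with $\|l\alpha\|\ge\gamma l^{-d}$ for all integers $l\ge1$.
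\end{dfn}

\chapter{Affine Actions on the Torus, Small Divisors}

\section{The Group $G_0$}
Let $G_0$ be the group of integer matrices
\[
g=\begin{pmatrix}\delta&b&c\\0&\varepsilon&a\\0&0&1\end{pmatrix},
\qquad \varepsilon=(-1)^b,\quad \varepsilon\delta=(-1)^a .
\]
We regard $\delta$ and $\varepsilon$ as characters of $G_0$. For each $\alpha\in\R$, the group acts on $\T^2=\R^2/\Z^2$ by
\begin{equation}\label{act}
g\cdot(\theta,\eta)=(\varepsilon\theta+a\alpha,\ \delta\eta+b\theta+c\alpha).
\end{equation}
Let $A,B,C$ be the elements with $(a,b,c)=(1,0,0)$, $(0,2,0)$, $(0,0,1)$ respectively. Thus
\[
A(\theta,\eta)=(\theta+\alpha,-\eta),\quad
B(\theta,\eta)=(\theta,\eta+2\theta),\quad
C(\theta,\eta)=(\theta,\eta+\alpha).
\]
The subgroup $G_1=\{\delta=\varepsilon=1\}$ has index four. It is generated by $A^2,B,C$, and is a lattice in the real Heisenberg group.

\begin{lem}
$G_0$ is the fundamental group of a closed oriented aspherical three-manifold $Y_0$.
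\end{lem}
\begin{proof}
The group $G_0$ acts properly and cocompactly on the real Heisenberg group, by left translations composed with conjugations by $\mathrm{diag}(\delta,\varepsilon,1)$. Such a conjugation multiplies $a,b,c$ by $\varepsilon,\varepsilon\delta,\delta$, so it preserves orientation.

It remains to show that $G_0$ is torsion-free. Since $G_1$ is torsion-free and contains all squares, it suffices to check that $g^2\neq1$ for $g\notin G_1$. For $(\delta,\varepsilon)=(-1,1)$, $(-1,-1)$, $(1,-1)$, the matrix $g^2$ has the entry $2a$, $-2b$, $2c+ab$ above the diagonal, respectively. This entry is non-zero by the parity conditions.
\end{proof}

\begin{lem}\label{G0coh}
Let $\alpha$ be Diophantine and $\chi\in\{1,\delta,\varepsilon,\varepsilon\delta\}$. Then the inclusion of the constants in $C^\infty(\T^2)\otimes\chi$ induces an isomorphism on $H^\bullet(G_0,\cdot)$. In degree $0$ this cohomology is $\R$ for $\chi=1$, and zero otherwise. In degrees $1$ and $2$ it is $\R$ for $\chi\in\{\varepsilon,\varepsilon\delta\}$, and zero otherwise.
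\end{lem}
\begin{proof}
Split $C^\infty(\T^2)$ into three $G_0$-invariant summands: the constants, the functions of $\theta$ with mean zero, and the functions with mean zero in $\eta$.

On the third summand $C-1$ is invertible, and $C$ is central in $G_1$. So this summand has no $G_1$-cohomology. Call the second summand $\cW$. The normal subgroup $\langle B,C\rangle\cong\Z^2$ of $G_1$ acts trivially on it. The generator $A^2$ of the quotient acts on $H^q(\Z^2,\R)\otimes\cW$ as a unipotent matrix tensored with a Diophantine rotation. Hence $A^2-1$ is invertible there, and $\cW$ has no $G_1$-cohomology either.

Finally, $H^1(G_1,\R)$ is spanned by $a$ and $b$, on which $G_0/G_1$ acts by $\varepsilon$ and $\varepsilon\delta$. By Poincar\'e duality, $H^2(G_1,\R)$ consists of the same two characters. Taking $G_0/G_1$-invariants proves the lemma.
\end{proof}

\section{The Rotation Number}
For $l\in\Z$ and $\omega\in\R$, put $\lambda_l(\omega)=4\cos(2\pi l\omega)-1$.

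\begin{lem}\label{rot}
There are a Diophantine number $\omega$, rational numbers $\omega_j\to\omega$, positive integers $L_j$ divisible by $j!$, and a constant $\gamma>0$ such that:
\begin{enumerate}
\item $|\lambda_l(\omega)|\ge\gamma\,3^{-|l|}$ and $|\lambda_l(\omega_j)|\ge\gamma\,3^{-|l|}$ for all $l$ and $j$;
\item $|\lambda_{L_j}(\omega)|\le\gamma^{-1}3^{-L_j}$ for all $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\varphi$ with $4\cos2\pi\varphi=1$. Then $|\lambda_l(\omega)|$ is comparable to $\min_\pm\|l\omega\pm\varphi\|$, with absolute constants. The number $e^{2\pi i\varphi}$ has minimal polynomial $2z^2-z+2$, so it is not a root of unity. Theorem \ref{baker} gives $\|k\varphi\|\ge\gamma_0|k|^{-d}$ for all $k\ne0$.

Let $L_1=2$, and let $L_{j+1}$ be the least multiple of $(j+1)!$ which is at least $9^{L_j}$. Then $L_{j+1}\le2\cdot9^{L_j}$. For integers $p_j$, consider the intervals
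\[
I_j=\{\omega':\ 3^{-L_j}\le L_j\omega'-\varphi-p_j\le2\cdot3^{-L_j}\}.
\]
The length of $I_j$ is at least $2/L_{j+1}$. We may therefore choose the $p_j$ so that $I_{j+1}\subset I_j$, and choose $\omega_j\in I_j$ with $L_{j+1}\omega_j\in\Z$. Let $\omega$ be the common point of the $I_j$. Then (2) holds.

Let $\omega'\in I_j$, $l\ge1$ and $m\in\{0,\pm1\}$, with $l+mL_j\neq0$. We have
\[
L_j\|l\omega'+m\varphi\|\ \ge\ \|(l+mL_j)\varphi\|-2l\,3^{-L_j}\ \ge\ \gamma_0(l+L_j)^{-d}-2l\,3^{-L_j}.
\]
Put $R_j=3^{L_j/(d+2)}$. It follows that there is $j_0$ such that
\begin{equation}\label{polyb}
\|l\omega'+m\varphi\|\ge\tfrac12\gamma_0(l+L_j)^{-d-1}\qquad\text{whenever } j\ge j_0,\ l\le R_j .
\end{equation}

Given $l\ge1$, let $j\ge j_0$ be minimal with $l\le R_j$. Minimality gives $L_j\le L_{j_0}+2l^{2d+4}$. So \eqref{polyb} bounds $\|l\omega'+m\varphi\|$ below by a constant times a fixed power of $l$, for all $\omega'\in I_j$. In the excluded case $l=L_j$, $m=-1$, the definition of $I_j$ gives the lower bound $3^{-l}$.

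Taking $m=0$ shows that $\omega$ is Diophantine. Taking $m=\pm1$ proves (1) for $\omega$, and for $\omega_i$ with $i\ge j$. If $i<j$, then
\[
\|l\omega_i\pm\varphi\|\ge\|L_{i+1}\varphi\|/L_{i+1}\ge\gamma_0L_j^{-d-1},
\]
which is again a polynomial bound in $l$. Since $\lambda_0=3$ and $\lambda_{-l}=\lambda_l$, this completes the proof.
\end{proof}

From now on we fix
\[
\alpha=\omega/2,\qquad \alpha_j=\omega_j/2,\qquad \lambda_l=\lambda_l(\omega).
\]
The number $\alpha$ is Diophantine.

\section{A System of Difference Equations}
Let $V$ be the space $C^\infty(\T^2)$ of real functions, with the $G_0$-action $gf=\delta(g)\,f\circ g^{-1}$. Over $\Z[G_0]$ define
\[
D=2(A^2+A^{-2})-1,\qquad E=16-B,\qquad
Q=\begin{pmatrix}D^2E^*&0&0\\-1&1-A&0\\0&-1&ED\end{pmatrix}.
\]
The operator $Q$ on $V^3$ depends on $\alpha$ through \eqref{act}. We write $\dot Q$ for its derivative in $\alpha$.

\begin{prop}\label{system}
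Let $v=(0,\ \sin2\pi\eta,\ D^{-1}E^{-1}\sin2\pi\eta)$.
\begin{enumerate}
\item $v$ is real-analytic, and it spans the kernel of $Q$ on $V^3$.
\item $Q^*$ is injective on $V^3$.
\item The equation $Q\dot v+\dot Qv=0$ has no solution $\dot v\in V^3$.
\item With $\alpha_j$ in place of $\alpha$, the same formula defines a smooth element $v^{(j)}$ of the kernel of $Q$, and $v^{(j)}\to v$ in $C^\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f_{l,m}=e^{2\pi i(l\theta+m\eta)}$. Then
\[
Df_{l,m}=\lambda_lf_{l,m},\qquad Bf_{l,m}=f_{l-2m,m}.
\]
So $D$ is injective, while $E$ and $E^*$ are invertible on $L^2$. A function fixed by $A^2$ does not depend on $\theta$. Since $\delta(A)=-1$, the kernel of $1-A$ consists of the odd functions $u=\sum_{m\ne0}u_mf_{0,m}$ of $\eta$. For such $u$,
\[
E^{-1}u=\sum_{m\ne0}\sum_{k\ge0}16^{-k-1}u_m\,f_{-2km,m}.
\]
Suppose that $ED^rf=u$. Writing $l=2k|m|$, the coefficient of $f_{-2km,m}$ in $f$ has modulus
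\begin{equation}\label{coef}
\frac{|u_m|}{16}\cdot\frac{4^{-l/|m|}}{|\lambda_l|^{r}} .
\end{equation}
For fixed $m$, we may take $l=L_j$ for all large $j$.

(1) Suppose $Q(v_1,v_2,v_3)=0$. Then $v_1=0$, the function $v_2=u$ is as above, and $EDv_3=u$. If $|m|\ge2$, then \eqref{coef} with $r=1$ and $l=L_j$ is at least a constant times $|u_m|(3/2)^{L_j}$. So $u_m=0$, and $u$ is a multiple of $\sin2\pi\eta$. Conversely, for $|m|=r=1$ the quantity \eqref{coef} is $O((3/4)^l)$. Hence $v$ exists and is real-analytic.

(2) The equation $Q^*(w_1,w_2,w_3)=0$ reads
\[
DE^*w_3=0,\qquad(1-A^{-1})w_2=w_3,\qquad ED^2w_1=w_2 .
\]
So $w_3=0$, and $w_2=u$ is as above. With $r=2$ and $l=L_j$, the quantity \eqref{coef} is at least a constant times $|u_m|(9/4)^{L_j}$. Hence $u=0$, and then $w_1=0$.

(3) The operator $E$ does not depend on $\alpha$, and $A$ fixes $u=\sin2\pi\eta$ for every $\alpha$. So the equation gives $\dot v_1=0$, then $\dot v_2=u'$ for an odd function $u'$ of $\eta$, and finally
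\[
D\dot v_3=E^{-1}u'-\dot Dv_3 .
\]
For even $l\ge0$, the coefficient of $f_{-l,1}$ in $\dot v_3$ is therefore
\[
\frac{4^{-l}}{16}\left(\frac{u'_1}{\lambda_l}-\frac{\dot\lambda_l\,u_1}{\lambda_l^2}\right),
\qquad \dot\lambda_l=-16\pi l\sin(2\pi l\omega).
\]
Along $l=L_j$ we have $|\sin(2\pi l\omega)|\to\sqrt{15}/4$. The first term contributes $O((3/4)^l)$, and the second at least a constant times $(9/4)^l$. So these coefficients are unbounded, which is impossible.

(4) By Lemma \ref{rot}(1), the bound $O((3/4)^l)$ holds for $\alpha_j$, uniformly in $j$. Each Fourier coefficient converges as $j\to\infty$, and the claim follows by dominated convergence.
\end{proof}

\chapter{A Three-Manifold, Twisted Cohomology}

\section{The Group $G$}
Adjoin to $G_0$ generators $\zeta=e_0,e_1,e_2,e_3$. Write the entries of the matrix
\[
(1+\zeta)I_3+(1-\zeta)Q
\]
as finite sums $\sum_g n_{ijg}\,g$, with $g\in G_0*\langle\zeta\rangle$ and $n_{ijg}\in\Z$. Define $G$ by the four relations
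\[
r_0=\zeta^2[\zeta,A][\zeta,C],\qquad
r_i=\prod_{j,g}\,(g\,e_j\,g^{-1})^{n_{ijg}}\quad(i=1,2,3).
\]
Here $[x,y]=xyx^{-1}y^{-1}$, and the products are taken in any fixed order. Let $Y$ be the three-manifold given by Lemma \ref{handles}. Neither $G$ nor $Y$ depends on $\alpha$.

Sending the new generators to $1$ defines a retraction $G\to G_0$. Through it, $G$ acts on $\T^2$, on $C^\infty(\T^2)$, and on the vector fields $\fX(\T^2)$. There is also a character $s:G\to\{\pm1\}$ with
\[
s|_{G_0}=\delta,\qquad s(\zeta)=-1,\qquad s(e_1)=s(e_2)=s(e_3)=1 .
\]
We extend the action on $V$ to $G$ by $gf=s(g)\,f\circ g^{-1}$.

\begin{lem}\label{Jlem}
On the modules $C^\infty(\T^2)$ and $\fX(\T^2)$, the Fox matrix $J$ and its adjoint $J^*$ are bijective. On the module $V$, the kernel of $J$ is spanned by $(0,v)$, and $J^*$ is injective.
\end{lem}
\begin{proof}
The elements $e_1,e_2,e_3$ act trivially on all three modules. On the first two $\zeta$ acts by $1$, and
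\[
J=\mathrm{diag}(4-A-C,\ 2I_3).
\]
Since $A$ and $C$ are isometries of the flat torus, a Neumann series inverts $J$ and $J^*$ in every Sobolev norm.

On $V$ the element $\zeta$ acts by $-1$, and
\begin{equation}\label{JV}
J=\mathrm{diag}(2-A-C,\ 2Q).
\end{equation}
The operators $A$ and $C$ are unitary on $L^2$. So a function killed by $2-A-C$, or by its adjoint, is fixed by both $A$ and $C$. It is then an odd function of $\eta$ invariant under an irrational rotation, hence zero. Now apply Proposition \ref{system}(1) and (2).
\end{proof}

Let $\kappa:G\to V$ be the cocycle which vanishes on $G_0$ and on $\zeta$, and has $\kappa_{e_i}=v_i$ for $i=1,2,3$. Formula \eqref{JV} holds for every rotation number. So $v^{(j)}$ defines a cocycle $\kappa^{(j)}$ for $\alpha_j$ in the same way. For each $g\in G$, the function $\kappa_g$ is real-analytic, and $\kappa^{(j)}_g\to\kappa_g$ in $C^\infty$.

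\section{The Module of Vector Fields}
The cocycle identity for $\kappa$ says that
\begin{equation}\label{big}
g\cdot(q,\tau,y)=\big(gq,\ \tau,\ s(g)y+e^\tau\kappa_g(gq)\big)
\end{equation}
is an action of $G$ on $\T^2\times\R\times\R$.

\begin{dfn}
Let $\cM$ be the $G$-module of vector fields on $\T^2\times\R\times\R$ of the form
\[
\xi+f_1\,\partial_\tau+f_2\,e^\tau\partial_y,\qquad \xi\in\fX(\T^2),\quad f_1,f_2\in C^\infty(\T^2).
\]
Exterior powers of $\cM$ are taken over $C^\infty(\T^2)=\wedge^0\cM$.
\end{dfn}

\begin{thm}\label{Ycoh}
$H^a(Y,\wedge^b\cM)=0$ whenever $a+b\in\{1,2\}$.
\end{thm}
\begin{proof}
\emph{The case $b=0$.} By Lemmas \ref{handles}(2) and \ref{Jlem}, the groups in question equal $H^a(G_0,C^\infty(\T^2))$. They vanish for $a=1,2$ by Lemma \ref{G0coh}.

\emph{The case $b=2$.} The ordered basis $e^\tau\partial_y,\partial_\eta,\partial_\theta,\partial_\tau$ defines a $G$-invariant flag in $\cM$. Its quotients are $C^\infty(\T^2)$ twisted by $s,\delta,\varepsilon,1$. Hence $\wedge^2\cM$ has a filtration whose quotients are twisted by $s\delta,s\varepsilon,s,\delta\varepsilon,\delta,\varepsilon$. The first three have no invariants, because $\zeta$ acts by $-1$. The last three have none by Lemma \ref{G0coh}.

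\emph{The case $b=1$.} There is an exact sequence of $G$-modules
\[
0\longrightarrow V\longrightarrow\cM\longrightarrow\fX(\T^2)\oplus C^\infty(\T^2)\,\partial_\tau\longrightarrow0 .
\]
By Lemma \ref{Jlem}, $J^*$ is injective on $\cM^4$. By Lemma \ref{handles}(1) we may therefore replace $Y$ by $G$.

Lemma \ref{G0coh} gives $H^0(G_0,V)=H^1(G_0,V)=0$. So \eqref{fox} shows that $H^1(G,V)$ is one-dimensional, spanned by $[\kappa]$. The invariants of the quotient module are the constant multiples of $\partial_\tau$, and
\[
g_*\partial_\tau-\partial_\tau=\kappa_g\,e^\tau\partial_y .
\]
Thus the first connecting map is an isomorphism. It follows that $H^0(G,\cM)=0$, and that $H^1(G,\cM)$ injects into
\[
H^1(G,\fX(\T^2))\oplus H^1(G,C^\infty(\T^2)).
\]
By \eqref{fox} and Lemma \ref{G0coh}, the second summand vanishes, and the first injects into the line $H^1(G_0,C^\infty(\T^2)\otimes\varepsilon)$, which is spanned by $a$. So the first summand is spanned by the cocycle $a\,\partial_\theta+c\,\partial_\eta$, where $a,c$ now denote the matrix entries. This cocycle is the derivative of \eqref{act} in $\alpha$.

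Suppose that $H^1(G,\cM)\ne0$. Then there is a cocycle of the form
\[
\mu_g=a(g)\,\partial_\theta+c(g)\,\partial_\eta+f_g\,e^\tau\partial_y .
\]
For a formal parameter $t$, the maps $(\mathrm{id}+t\mu_g)\circ g$ define an action of $G$ modulo $t^2$. It has the form \eqref{big}, with $\alpha+t$ in place of $\alpha$ and some $\kappa+t\dot\kappa$ in place of $\kappa$.

Since $\kappa$ vanishes on $G_0$, the restriction of $\dot\kappa$ to $G_0$ is a cocycle with values in $V$. After subtracting a coboundary from $\dot\kappa$, we may assume that this restriction is zero. Put $\dot v_i=\dot\kappa_{e_i}$. By \eqref{JV}, the relations $r_1,r_2,r_3$ now say that
\[
(Q+t\dot Q)(v+t\dot v)\equiv0\pmod{t^2}.
\]
This contradicts Proposition \ref{system}(3).
\end{proof}

\chapter{Units, Solvable Groups}

Solvable groups built from the units of a number field are familiar from the work of Inoue and of Oeljeklaus and Toma \cite{OT}. We need a two-step version which carries an action of the group $U$ of Theorem \ref{univ}.

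\section{The Groups $N$ and $S$}
Let $\K=\kk(\sqrt{13})\subset\R$, a totally real field of degree $8$. Denote its non-trivial automorphism over $\kk$ by a bar. Give $\K^4\oplus\kk$ the Lie bracket for which $\kk$ is central and
\[
[x,x']=\frac{\langle x,\bar x'\rangle-\langle\bar x,x'\rangle}{\sqrt{13}}\in\kk,\qquad x,x'\in\K^4 .
\]
Let $\fn=(\K^4\oplus\kk)\otimes_\Q\R$. Let $N$ be the corresponding simply connected Lie group, of dimension $36$. It contains the cocompact lattice
\[
\Lambda=\exp\big(\cO_\K^4\oplus\tfrac1{26}\cO_\kk\big).
\]
The group $U$ acts on $\K^4$, and trivially on $\kk$. A unit $u\in\cO_\K^\times$ acts by $u$ on $\K^4$ and by $u\bar u$ on $\kk$. These are commuting actions by automorphisms of $N$ which preserve $\Lambda$.

Let $\sigma$ and $\rho$ range over the real embeddings of $\K$ and $\kk$, with $\sigma_0$ and $\rho_0$ the inclusions. Write $\bar\sigma(x)=\sigma(\bar x)$. Then
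\[
\fn=\bigoplus_\sigma\fn_\sigma\oplus\bigoplus_\rho\R Z_\rho,\qquad\dim\fn_\sigma=4 .
\]
The only non-zero brackets are the perfect pairings $\fn_\sigma\times\fn_{\bar\sigma}\to\R Z_\rho$, where $\rho=\sigma|_\kk$. Put
\[
\fu=\fn_{\sigma_0}=\R^{3,1},\qquad Z=Z_{\rho_0}.
\]

Given two units $u_1,u_2$, write $u^n=u_1^{n_1}u_2^{n_2}$ for $n\in\Z^2$. Define linear forms on $\R^2$ by
\[
w_\sigma(t)=t_1\log|\sigma u_1|+t_2\log|\sigma u_2|,\qquad
w_{\sigma|_\kk}=w_\sigma+w_{\bar\sigma},\qquad \tau=w_{\rho_0}.
\]

\begin{lem}\label{units}
One can choose $u_1,u_2\in\cO_\K^\times$ and $0\ne\ell\in\R^2$ so that:
\begin{enumerate}
\item $u_1$, $u_2$ and $u_1\bar u_1$ are positive, and $u_2\bar u_2$ is negative;
\item $\ker\tau=\R\ell$;
\item the numbers $w_\sigma(\ell)$ for $\sigma\neq\sigma_0$ and $w_\rho(\ell)$ for $\rho\ne\rho_0$ are non-zero, and no two of them sum to zero;
\item there are $\gamma,d>0$ with $|k\cdot\ell|\ge\gamma|k|^{-d}$ for all non-zero $k\in\Z^2$.
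\end{enumerate}
\end{lem}
\begin{proof}
By Dirichlet's theorem, the vectors $(\log|\sigma u|)_\sigma$ of the units form a lattice in $P=\{\sum x_\sigma=0\}\subset\R^8$. Let $P_0\subset P$ be the hyperplane $x_{\sigma_0}+x_{\bar\sigma_0}=0$. A linear form which vanishes on $P_0$ is a combination of $x_{\sigma_0}+x_{\bar\sigma_0}$ and the sum of the other six coordinates. Each form which must not vanish in (3) is non-zero, omits $x_{\sigma_0}$, and involves at most four coordinates. So there is a point $p\in P_0$ at which none of them vanishes.

Pick $p'\in P\setminus P_0$. Take $u_1$ to be the square of a unit, and $u_2$ to be $(3+\sqrt{13})/2$ times the square of a unit. Then (1) holds, because $(3+\sqrt{13})/2$ has norm $-1$ over $\kk$. The rays through any coset of a lattice are dense. We may therefore take the logarithmic vectors of $u_1,u_2$ arbitrarily close in direction to $p+p'$ and $p-p'$. Their span then meets $P_0$ in a line close to $\R p$. This gives (2) and (3).

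If $\tau(n)=0$ for some non-zero $n\in\Z^2$, then $u^n\bar u^n=\pm1$. So all $w_\rho$ vanish on $\R n=\R\ell$, contrary to (3). Since $k\cdot\ell$ is a fixed non-zero multiple of $\tau(-k_2,k_1)$, Theorem \ref{baker} gives (4).
\end{proof}

Let $S=N\rtimes\R^2$, where $t$ acts by $e^{w_\sigma(t)}$ on $\fn_\sigma$ and by $e^{w_\rho(t)}$ on $Z_\rho$. For $n\in4\Z\times2\Z$ the unit $u^n$ is a square, so $n$ acts as $u^n$. Hence
\[
\Lambda_S=\Lambda\rtimes(4\Z\times2\Z)
\]
is a cocompact lattice in $S$. We identify the Lie algebra $\fn\oplus\R^2$ with the left-invariant vector fields on $S$. It has the subalgebra
\[
\fp=\fu\oplus\R\ell .
\]
Note that $w_{\sigma_0}(\ell)=-w_{\bar\sigma_0}(\ell)\neq0$.

\section{Cohomology Along $\fu$}
Write $C^\infty(\Lambda\backslash N)=\R\oplus\cE_2\oplus\cE_3$. Here $\cE_2$ consists of the functions of mean zero which are invariant under the centre of $N$. The space $\cE_3$ consists of the functions with mean zero along the orbits of the centre. For Heisenberg groups, the following lemma is due to Cosentino and Flaminio \cite{CoFl}.

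\begin{lem}\label{nil}
Let $\Omega$ be an open subset of a Euclidean space, and $i\in\{2,3\}$. Then
\[
H^a(\fu,C^\infty(\Omega,\cE_i))=0\qquad\text{for }a\le3 .
\]
Moreover, an $\exp(\fu)$-invariant function in $L^2(\Lambda\backslash N)$ is constant.
\end{lem}
\begin{proof}
We may complexify. Let $X_1,\dots,X_4$ be a basis of $\fu$. The non-zero elements of a fractional ideal have norms bounded away from zero. So each real embedding of such an element $\xi$ has modulus at least a constant times a fixed power of $|\xi|^{-1}$, where $|\xi|$ is the largest modulus of a conjugate.

Expand the functions in $\cE_2$ in Fourier series on the torus $(\K^4\otimes\R)/\cO_\K^4$. The characters are indexed by non-zero vectors $\xi$ in a lattice of $\K^4$, and the frequency along $\fu$ is $\sigma_0(\xi)$. By the bound above, $\sum X_k^2$ has a continuous inverse on $\cE_2$. This operator is null-homotopic on the cochain complex, so the complex is acyclic.

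Now decompose the $L^2$-closure of $\cE_3$ under the centre. The characters are indexed by the non-zero elements $\xi$ of a fractional ideal of $\kk$, and $Z$ acts by $2\pi i\rho_0(\xi)\neq0$. Choose $X'_k\in\fn_{\bar\sigma_0}$ with $[X_k,X'_m]=\delta_{km}Z$. Let $\fc$ be the centraliser of all the $X_k$ and $X'_k$. Then $\fn=\fu\oplus\fn_{\bar\sigma_0}\oplus\fc$.

By the Stone--von Neumann theorem, the summand of index $\xi$ is $L^2(\R^4,\cH_\xi)$. Here $\cH_\xi$ is a unitary representation of $\exp\fc$, and
\[
X_k=2\pi i\,x_k,\qquad X'_k=-\rho_0(\xi)\,\partial/\partial x_k .
\]
The factors $\rho_0(\xi)^{\pm1}$ grow at most polynomially in $|\xi|$, so they are dominated by derivatives along the centre. The space of smooth vectors is therefore the Schwartz space
\[
\cE_3=\cS(\R^4,\cH^\infty),
\]
where $\cH^\infty$ is the space of smooth vectors for $\exp\fc$ in $\bigoplus_\xi\cH_\xi$.

Our complex is thus the Koszul complex of $x_1,\dots,x_4$ on $\cS(\R^4,\cW)$, for the Fr\'echet space $\cW=C^\infty(\Omega,\cH^\infty)$. By Hadamard's lemma, multiplication by $x_1$ is injective, and restriction to $x_1=0$ identifies its cokernel with $\cS(\R^3,\cW)$. Repeating this shows that $x_1,\dots,x_4$ is a regular sequence. Hence the complex is exact in degrees below $4$.

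Finally, neither model contains a non-zero $\exp(\fu)$-invariant $L^2$-vector.
\end{proof}

\chapter{The Poisson Manifold}

\section{Construction}
Use Theorem \ref{univ} to write $Y=\Hy^3/\Gamma$. Projecting paths from $x_0$ to $gx_0$ defines a homomorphism $\Gamma\to\pi_1(Y)$, which kills every element with a fixed point. Through $\Gamma\to\pi_1(Y)\to G$ we pull back $s$, $\kappa$, $\cM$ and the action on $\T^2$.

Let $\Delta\subset\Lambda\rtimes(\Gamma\times\Z^2)$ be the subgroup of triples $(h_0,g,n)$ with
\begin{equation}\label{cong}
n_1\equiv\varpi(g)\pmod4,\qquad(-1)^{n_2}=s(g).
\end{equation}
Here $(g,n)$ acts on $\Lambda$ by $u^ng$. The projection $\Delta\to\Gamma$ is onto, with kernel $\Lambda_S$. By Lemma \ref{units}(1), for $(g,n)$ as in \eqref{cong} we have
\begin{equation}\label{scal}
u^ng\,Z=s(g)\,e^{\tau(n)}Z,\qquad u^ng|_\fu=e^{w_{\sigma_0}(n)}g .
\end{equation}
Put $\widetilde M=\Hy^3\times\T^2\times S$. We write its points as $(x,q,h,t)$, with $h\in N$ and $t\in\R^2$. Define
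\begin{equation}\label{deck}
(h_0,g,n)\cdot(x,q,h,t)=\Big(gx,\ gq,\ h_0\cdot(u^ng)(h)\cdot\exp\big(e^{\tau(t+n)}\kappa_g(gq)Z\big),\ t+n\Big).
\end{equation}

\begin{prop}\label{constr}
Formula \eqref{deck} defines an action of $\Delta$, and $M=\Delta\backslash\widetilde M$ is a closed connected real-analytic manifold of dimension $43$. The distribution $T\Hy^3\oplus\fp$ descends to a foliation $\F$ of $M$. It is the symplectic foliation of a real-analytic Poisson structure $\Pi$ of rank $8$.
\end{prop}
\begin{proof}
The cocycle identity for $\kappa$ and \eqref{scal} show that \eqref{deck} is an action. It is real-analytic, since each $\kappa_g$ is. The group $\Delta/\Lambda$ has finite index in $\Gamma\times\Z^2$, so it acts properly and cocompactly on $\Hy^3\times\R^2$. If $(g,n)$ fixes a point there, then $n=0$, so $\varpi(g)=0$ and $g=1$. Since $\T^2$ and $\Lambda\backslash N$ are compact, the action on $\widetilde M$ is free, proper and cocompact.

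The differential of \eqref{deck} acts on $T\Hy^3$ through $g$. On the left-invariant fields $X\in\fn$ and $T\in\R^2$, and on $\xi\in\fX(\T^2)$, it acts by
\begin{equation}\label{frame}
X\mapsto\pm gX,\qquad T\mapsto T+\tau(T)\,\kappa_g\,Z,\qquad
\xi\mapsto g_*\xi+\big((g_*\xi)\kappa_g\big)Z .
\end{equation}
The sign is constant on each $\fn_\sigma$ and each $\R Z_\rho$. It is $+1$ on $\fu$ and $s(g)$ on $Z$. Since $\tau(\ell)=0$, the vector field $\ell$ is $\Delta$-invariant. So is the involutive distribution $T\Hy^3\oplus\fp$.

Let $\vartheta:T\Hy^3\oplus\fu\oplus\R\ell\to\fu=\R^{3,1}$ be the projection. By \eqref{frame}, the leafwise $1$-form
\[
\beta=\langle x,\vartheta\rangle
\]
is $\Delta$-invariant. Parametrise a leaf in $\widetilde M$ by $(x,r,y)\mapsto(x,q,h\exp y,t+r\ell)$, with $r\in\R$ and $y\in\fu$. In these coordinates
\[
\beta=\langle p,\mathrm dy\rangle,\qquad p=e^{-w_{\sigma_0}(t+r\ell)}\,x .
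\]
Since $w_{\sigma_0}(\ell)\ne0$, the map $(x,r)\mapsto p$ is a diffeomorphism onto an open cone in $\R^{3,1}$. Hence $\mathrm d\beta$ is a leafwise symplectic form, and it defines $\Pi$.
\end{proof}

Replacing $(\alpha,\kappa)$ by $(\alpha_j,\kappa^{(j)})$ in \eqref{deck} gives closed Poisson manifolds $M_j$ in the same way. All of them are quotients of the same Poisson manifold $(\widetilde M,\widetilde\Pi)$.

\begin{prop}\label{conv}
There are diffeomorphisms $M\to M_j$ such that the pulled back Poisson structures $\Pi_j$ converge to $\Pi$ in $C^\infty$.
\end{prop}
\begin{proof}
Choose $\psi\in C_c^\infty(\Hy^3)$ with $\sum_{g\in\Gamma}\psi(g^{-1}x)=1$. Write \eqref{act} as $gq=g_{\rm lin}q+\alpha\,m_g$, where $m_g=(a,c)\in\R^2$. Put
\[
\hat m(x)=\sum_g\psi(g^{-1}x)\,m_g,\qquad\hat\kappa(x,q)=\sum_g\psi(g^{-1}x)\,\kappa_g(q).
\]
The cocycle identities give
\[
\hat m(gx)=m_g+g_{\rm lin}\hat m(x),\qquad
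\hat\kappa(gx,gq)=\kappa_g(gq)+s(g)\,\hat\kappa(x,q).
\]
Define $\hat\kappa^{(j)}$ from $\kappa^{(j)}$ in the same way. With $q_j=q+(\alpha_j-\alpha)\hat m(x)$, let
\[
\Phi_j(x,q,h,t)=\Big(x,\ q_j,\ h\cdot\exp\big(e^{\tau(t)}(\hat\kappa^{(j)}(x,q_j)-\hat\kappa(x,q))Z\big),\ t\Big).
\]
By these identities and \eqref{scal}, the diffeomorphism $\Phi_j$ of $\widetilde M$ carries the action of $\Delta$ defining $M$ to the action defining $M_j$. The sums above are locally finite, so $\Phi_j\to\mathrm{id}$ in $C^\infty$ on compact sets. Hence the $\Delta$-invariant bivectors $\Phi_j^*\widetilde\Pi$ converge to $\widetilde\Pi$ in the same sense. Since $M$ is compact, the claim follows.
\end{proof}

\section{Leafwise Cohomology}
\begin{prop}\label{reduce}
For $a+b\le2$,
\[
H^a(\F,\wedge^b\nu)\cong H^a(Y,\wedge^b\cM)\oplus H^{a-1}(Y,\wedge^b\cM).
\]
\end{prop}
\begin{proof}
Regard cochains on $M$ as $\Delta$-invariant cochains on $\widetilde M$, and express them in left-invariant frames on $S$. For fixed $(x,q)$, their coefficients are functions on $\Lambda_S\backslash S$. We can average these over the orbits of the centre of $N$, over the orbits of $N$, and over all of $\Lambda_S\backslash S$.

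Both $\Delta$ and right translations by $S$ preserve these fibrations and the normalised measures on their fibres. Moreover, the coefficients in \eqref{frame} do not depend on the point of $S$. So the three averages preserve $\Delta$-invariance and commute with the differential. They split the complex as
\[
\Omega^\bullet(\F,\wedge^b\nu)=\cC_0\oplus\cC_1\oplus\cC_2\oplus\cC_3 .
\]
In $\cC_0$ the coefficients are constant on $S$. In $\cC_1$ they are independent of $h$ and have mean zero in $t$. In $\cC_2$ and $\cC_3$ they lie, as functions of $h$, in $\cE_2$ and $\cE_3$.

\begin{enumerate}
\item \emph{The complexes $\cC_2$ and $\cC_3$.} The manifold $M$ is a bundle with fibre $\Lambda\backslash N$ over $M'=(\Delta/\Lambda)\backslash(\Hy^3\times\T^2\times\R^2)$. The vertical part of $T\F$ is $\fu$. Filter $\cC_i$ by the number of leafwise covectors which annihilate $\fu$. The associated graded differential is the differential along $\fu$, and it is $C^\infty(M')$-linear.

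Over a chart $\Omega$ of $M'$, the graded complex computes the cohomology of $\fu$ with coefficients in $C^\infty(\Omega,\cE_i)$, tensored with a finite-dimensional nilpotent $\fu$-module. Such a module is an iterated extension of trivial ones. So this cohomology vanishes in degrees at most $3$, by Lemma \ref{nil}. A partition of unity on $M'$ makes the vanishing global. Hence $H^a(\cC_i)=0$ for $a\le3$.

\item \emph{Weights.} The vector field $\ell$ on $M$ is tangent to $\F$. By Cartan's formula, $\mathcal L_\ell$ is null-homotopic on each $\cC_i$. On $\cC_0\oplus\cC_1$ it acts on a coefficient $f$ as $\partial_\ell f+wf$, where $w\in\R$ is the sum of the weights of the frame elements which $f$ multiplies.

Let $\ell^*$ be the leafwise covector dual to $\ell$. The weight is zero on $T^*\Hy^3$ and $\ell^*$, and on the normal directions $T\T^2$, $\R^2/\R\ell$ and $Z$. It is $-w_{\sigma_0}(\ell)=w_{\bar\sigma_0}(\ell)$ on $\fu^*$. On the remaining normal directions it takes the values listed in Lemma \ref{units}(3). The maps \eqref{frame} preserve weights.

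By Fourier series in $t$ and Lemma \ref{units}(4), $\mathcal L_\ell$ is invertible on $\cC_1$. It is also invertible on the summands of $\cC_0$ of non-zero weight. All these complexes are therefore acyclic.

\item \emph{Weight zero.} Let $\cC_{00}\subset\cC_0$ be the subcomplex formed from frame elements of weight zero. By Lemma \ref{units}(3), a product of at most two frame elements has weight zero only if each factor does. So $\cC_{00}$ is the whole weight zero part of $\cC_0$ in the degrees $a\le2-b$. The two complexes have the same cohomology in those degrees.

Identify $\R^2/\R\ell$ with $\R\partial_\tau$ by means of $\tau$, and the left-invariant field $Z$ with $e^\tau\partial_y$. Then \eqref{frame} becomes the action of \eqref{big} on $\cM$. Since $[\fu,\R^2]\subset\fu$ and $[\fu,Z]=0$, the differential on $\cC_{00}$ is just the de Rham differential of $\Hy^3$. Thus
\[
\cC_{00}=\Omega^\bullet(\Hy^3,\wedge^b\cM)^\Gamma\ \oplus\ \ell^*\wedge\Omega^{\bullet-1}(\Hy^3,\wedge^b\cM)^\Gamma .
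\]

The point stabilisers in $\Gamma$ are finite and act trivially on $\wedge^b\cM$. By the Poincar\'e lemma with parameters and averaging, the $\Gamma$-invariant forms give a fine resolution of the local system $\wedge^b\cM$ on $Y=\Hy^3/\Gamma$. They therefore compute $H^\bullet(Y,\wedge^b\cM)$.\qedhere
\end{enumerate}
\end{proof}

\section{The Counterexample}
\begin{thm}
The Poisson manifold $(M,\Pi)$ has $H^2_\Pi(M)=0$. The Poisson structures $\Pi_j$ converge to $\Pi$ in $C^\infty$, and no homeomorphism of $M$ carries the symplectic foliation of any $\Pi_j$ to that of $\Pi$. In particular, $\Pi$ is infinitesimally rigid but not rigid.
\end{thm}
\begin{proof}
By Proposition \ref{reduce} and Theorem \ref{Ycoh}, $H^a(\F,\wedge^b\nu)=0$ for $a+b=2$. Lemma \ref{filt} gives $H^2_\Pi(M)=0$. The convergence is Proposition \ref{conv}.

Let $f$ be a continuous function on $M$ which is constant on the leaves of $\Pi$, and lift it to $\widetilde M$. It does not depend on $x$. By the last assertion of Lemma \ref{nil}, it does not depend on $h$. The flow of $\ell$ on $\R^2/(4\Z\times2\Z)$ is minimal by Lemma \ref{units}(4), so $f$ does not depend on $t$. Thus $f$ is a $\Gamma$-invariant function on $\T^2$.

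The map $\Gamma\to\pi_1(Y)$ is onto, since loops in $Y$ lift to paths in $\Hy^3$. Hence $f$ is invariant under $A^2$ and $C$. These are the translations by $(2\alpha,0)$ and $(0,\alpha)$, and $\alpha$ is irrational. So $f$ is constant.

On the other hand, $\alpha_j$ is rational, say with denominator $k$. The function $\cos(2\pi k\theta)$ on $\widetilde M$ is constant on leaves, and it descends to $M_j$. So $\Pi_j$ has a non-constant Casimir function. A homeomorphism of foliations would turn it into a non-constant continuous function which is constant on the leaves of $\Pi$, and we have just shown that there is none.
\end{proof}

\begin{rmrk}
Since $H^2_\Pi(M)=0$, every formal deformation of $\Pi$ is trivial. So formal rigidity does not imply rigidity either. As the convergence is in $C^\infty$, the structure $\Pi$ also fails to be rigid in the $C^k$-topology for every finite $k$.
\end{rmrk}

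\addcontentsline{toc}{chapter}{Bibliography}
\end{document}
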